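\documentclass[oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,tikz-cd,hyperref}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\DeclareMathOperator{\DT}{DT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spe}{sp}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
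\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\fK}{\mathfrak K}
\newcommand{\tZ}{\widetilde{\mathfrak Z}}
\newcommand{\tE}{\widetilde E}
\newcommand{\tI}{\widetilde I}
\newcommand{\tK}{\widetilde{\mathcal K}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\sF}{\mathsf F}
\newcommand{\sC}{\mathsf C}
\newcommand{\sL}{\mathsf L}
\newcommand{\sx}{\mathsf x}
\newcommand{\vir}{\mathrm{vir}}

\begin{document}
\title{Donaldson--Thomas Invariants and Conifold Transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine how the Donaldson--Thomas invariants of a Calabi--Yau threefold change under a conifold transition.
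The formula holds for sheaves of every rank, including sheaves supported on surfaces.
To prove it we construct virtual classes for moduli of sheaves on the intermediate nodal threefold, working relative to a stack of matrix factorisations.
These classes are both specialised from the smoothing and pushed forward from moduli of perverse coherent sheaves on the resolution.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

There are two elementary ways of passing from one Calabi--Yau\footnote{Throughout, this means a smooth complex projective threefold with trivial canonical bundle and $H^1(\cO)=0$.} threefold to another.
One is the flop, whose effect on Donaldson--Thomas (DT) curve counts was found by Toda \cite{TodaFlop} and Calabrese \cite{Cal}.
The other is the conifold transition, which changes the Hodge numbers and is expected to link different deformation families \cite{Reid}.
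We ask what a conifold transition does to DT invariants, for sheaves of arbitrary rank.

A conifold transition is a diagram
\[
Y \xrightarrow{\ f\ } X \rightsquigarrow X_b
\]
in which $X$ has $N$ ordinary double points, $f$ is a projective small resolution and $X_b$ is a smoothing.
Divisor classes on $X_b$ correspond to those on $Y$ which are orthogonal to the $N$ exceptional curves.
Dually, there is a map $f_*$ from curve classes on $Y$ to curve classes on $X_b$.

An ample class on $X$ defines a slope for sheaves of dimension at least two, both on $X_b$ and on $Y$.
Let $\DT(\alpha)\in\QQ$ be the generalised DT invariant \cite{Thomas,JS} which counts slope-semistable sheaves of Chern character $\alpha$ (Definition \ref{def:DT}).
Fixing the rank and first Chern class, we form the series
\[
\DT_{r,D}=\sum_{\beta,n}\DT(r,D,-\beta,-n)\,Q^\beta q^n .
\]
Write $f_*$ also for the substitution $Q^\beta\mapsto Q^{f_*\beta}$, and let $\mathrm M(q)=\prod_{m\ge1}(1-q^m)^{-m}$ be the MacMahon function.

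\begin{thm*}[Theorem \ref{thm:main}]
For every $r\ge0$ and every divisor class $D$ on $X_b$, with $(r,D)\neq(0,0)$,
\begin{equation}\label{star}\tag{$\star$}
\DT_{r,D}(X_b)=\mathrm M\big((-1)^rq\big)^{-rN}\cdot f_*\DT_{r,D}(Y).
\end{equation}
\end{thm*}

No coprimality assumption is made.
For $r\ge2$ this is a formula for holomorphic Casson invariants.
For $r=0$ it concerns the D4--D2--D0 series, the subject of the S-duality conjecture.
It says that the series of $X_b$ is obtained from that of $Y$ by setting the variables of the exceptional curves equal to one.

The difficulty lies in the nodal fibre.
A limit of stable sheaves on $X_b$ need not be a perfect complex on $X$.
If it is not, it has infinitely many non-zero self-Ext groups, and the usual construction of a virtual class breaks down.
Our starting point is that the failure to be perfect has a simple universal model.
Near a node with equation $xy-zw=\tau$, Kn\"orrer periodicity attaches to a family of sheaves a pair of matrices with $AA'=A'A=\tau$.
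We show that, locally, the moduli space $M$ of sheaves on the degeneration is virtually smooth over the stack $\fZ$ of such pairs.

The general fibre of $\fZ$ is smooth, while its special fibre is reducible.
The components of the special fibre are birational to spaces on which one has also chosen a subspace between $\operatorname{im}A$ and $\ker A'$.
Such a subspace turns out to be exactly the datum needed to lift a sheaf on $X$ to a suitable perverse coherent sheaf on $Y$.
If $\pi\colon M_Y\to M_0$ denotes the space of these lifts, we obtain the following.

\begin{thm*}[Theorems \ref{thm:smoothing} and \ref{thm:resolution}]
The moduli space $M_0$ of stable sheaves, or of Joyce--Song pairs, on the nodal threefold\footnote{See Subsection \ref{sub:moduli} for the precise definition.} carries a virtual class.
It is the specialisation of the virtual class of $M_b$, and it equals $\pi_*[M_Y]^\vir$.
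\end{thm*}

Thus perverse DT invariants, which Calabrese used to cross a flop, also compute the invariants of the smoothing.
Hall algebra identities then lead to \eqref{star}.
Here there is one more obstacle: a semistable sheaf on $Y$ can have factors whose first Chern classes do not exist on $X_b$.
Their contributions cancel, by Friedman's relation among the exceptional curves.

The Gromov--Witten analogue of \eqref{star} is due to Li and Ruan \cite{LR}, and the rank one case to Hu and Li \cite{HuLi}.
Both rest on degeneration formulae for curves.
For two-dimensional sheaves, Toda proved a flop formula \cite{TodaS}.
Feyzbakhsh and Thomas \cite{FT} showed that all DT invariants are universal expressions in those of rank one, a result now unconditional by \cite{LLPZ}.
Those expressions depend on an ample class on $Y$, and we do not use them.
Several of our tools have precedents.
The equations $AA'=A'A=\tau$ are also the local model for torsion-free sheaves on nodal curves \cite{Faltings}.
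Grassmannians of lifts to perverse sheaves appear for surfaces in \cite{NY}.
We glue cones in the manner of Chang and Li \cite{CL}, and the last step of the proof adapts the torsion pair argument of \cite{Cal}.
We treat only nodes, and only projective resolutions.

\subsubsection*{Outline}
The first section describes sheaves near a node and introduces the moduli spaces.
The second constructs and compares the virtual classes.
The third derives \eqref{star}.
Some general facts about normal cones are collected in the appendix.

\subsubsection*{Conventions}
Schemes and stacks are locally of finite type over $\CC$.
Duals and tensor products of complexes are derived.
Derived categories carry their $\infty$-categorical enhancements, so cones are functorial.
We write $\LL$ for cotangent complexes and $\TT$ for their duals.
Given a morphism $T\to\fZ$, a family of complexes $G$ parameterised by $T$ has an \emph{Atiyah class} $G\to G\otimes\LL_{T/\fZ}[1]$ \cite{Illusie}.
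It is natural in $G$, and it is compatible with base change and with pushforward along the fibres.
When the family is pulled back from $\fZ$, its Atiyah class has a natural null-homotopy.

\section{Nodes}

\subsection{Conifold Transitions}
The following data are fixed for the whole paper.

\begin{situation}\label{situation}
Let $B$ be a smooth affine curve and $t$ a function on it with a single, simple zero $0$.
Let $\cX\to B$ be a flat projective family, with a relatively ample class $H$, such that:
\begin{itemize}
\item the fibres $X_b$, for $b\ne0$, are Calabi--Yau threefolds;
\item the fibre $X=X_0$ is smooth apart from $N$ ordinary double points;
\item there is a small resolution $f\colon Y\to X$ with $Y$ a Calabi--Yau threefold.
\end{itemize}
For a node $p$ we write $C_p=f^{-1}(p)$ and $S_p=\cO_{C_p}(-1)$.
\end{situation}

As DT invariants are deformation invariant \cite{JS}, we may replace $B$ by an \'etale neighbourhood of $0$.
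Since $H^1(\cO_X)=H^2(\cO_X)=0$, we may then assume that $\omega_{\cX/B}$ is trivial and that line bundles on $X$ extend to $\cX$.
The vanishing cycles are three-spheres, so $\Pic X_b=\Pic X$.
This is the group of line bundles on $Y$ of degree zero on every $C_p$.
Let $f_*\colon H^4(Y,\QQ)\to H^4(X_b,\QQ)$ be the transpose of the inclusion.

On a Calabi--Yau threefold, let $\Gamma\subset H^{\mathrm{ev}}(\QQ)$ be the lattice spanned by the Chern characters of line bundles and the integral classes $(0,0,\beta,n)$.
It contains all Chern characters.
Call $\alpha=(r,D,\beta,n)\in\Gamma_Y$ \emph{balanced} if $D\cdot C_p=0$ for all $p$, and in that case put $f_*\alpha=(r,D,f_*\beta,n)\in\Gamma_{X_b}$.
A line bundle $L$ on $X$ has the same Euler characteristic on $Y$, $X$ and $X_b$.
By Riemann--Roch, $f_*$ therefore preserves the Euler form, and $f_*\alpha$ is characterised by
\begin{equation}\label{eq:push}
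\chi(f_*\alpha\otimes L)=\chi(\alpha\otimes f^*L)\qquad\text{for all }L\in\Pic X .
\end{equation}

\begin{lem}\label{lem:friedman}
If $\alpha$ is not balanced then $\sum_p|c_1(\alpha)\cdot C_p|\ge2$.
\end{lem}
\begin{proof}
It suffices to find a relation $\sum\lambda_p[C_p]=0$ with all $\lambda_p\neq0$, which is Friedman's condition \cite{Friedman}.
In the exact vanishing cycle sequence $H^3(X_b,\CC)\to\bigoplus_p\CC\to H^4(X,\CC)=H^4(Y,\CC)$, the $p$-th generator maps to $\pm[C_p]$.
For small $b$, the holomorphic volume form has a non-zero period on each vanishing sphere.
These periods give the relation.
\end{proof}

\subsection{Matrix Factorisations}
Fix a node $p$.
By the Morse lemma it has an affine \'etale neighbourhood $U\to\cX$ with an \'etale map to $\{xy-zw=\tau\}\subset\mathbb A^4\times B$, for some $\tau\in\cO(B)$.
After shrinking, $\tau$ vanishes only at $0$, and exactly one point of $U$ lies over a node.
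The matrices
\[
\varphi=\begin{pmatrix}x&z\\w&y\end{pmatrix},\qquad
\psi=\begin{pmatrix}y&-z\\-w&x\end{pmatrix}
\]
satisfy $\varphi\psi=\psi\varphi=\tau$.

Let $R$ be a finitely generated $\cO(B)$-algebra.
A \emph{factorisation} is a $\ZZ/2$-graded $R$-module $V=V_0\oplus V_1$ with an odd endomorphism $d$ such that $d^2=\tau$.
It is \emph{finite} if $V$ is finitely generated and projective.
The \emph{trivial} factorisations are the two of rank $(1,1)$ with differentials $(1,\tau)$ and $(\tau,1)$.
Locally, a contractible finite factorisation is a sum of trivial ones.
The linear maps between two factorisations form a two-periodic complex $\Hom(V,V')$, and its even cocycles are the \emph{morphisms}.
A morphism of $R$-flat factorisations is an \emph{equivalence} if it is a quasi-isomorphism on the fibre at every point of $\Spec R$ where $\tau$ vanishes.

\begin{lem}\label{lem:equiv}
If $g$ is an equivalence and $V$ is finite, then $\Hom(V,g)$ is a quasi-isomorphism.
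\end{lem}
\begin{proof}
The complex $\Hom(V,\cone g)$ has flat terms.
It is exact on every fibre, because $V$ is contractible where $\tau\ne0$ and $\cone g$ is contractible where $\tau=0$.
By noetherian induction such a complex is exact.
\end{proof}

An $R$-flat coherent sheaf $E$ on $U_R$ defines a factorisation $K(E)$.
Both of its graded pieces are the module of sections of $E^{2}=E\oplus E$.
The differential is $\varphi$ on the even piece and $\psi$ on the odd one.

Conversely, let $V$ be finite.
Then $\Hom(V,K(\cO))$ is a two-periodic complex of vector bundles on $U_R$, and both it and its dual are exact on fibres.
Let $\cK(V)$ be the cokernel of the transpose of the differential leaving its even term.
This is a flat family of maximal Cohen--Macaulay sheaves, and its formation commutes with base change.
Maps $\cK(V)\to E$ are the same as morphisms $V\to K(E)$.

We recall two facts about the nodal fibre $U_0$.
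First, $\Hom(V,K(E))$ computes the cone of $\cK(V)^\vee\otimes E\to\RHom(\cK(V),E)$, which is Tate cohomology \cite{Buchweitz}.
Second, $K$ is an equivalence from the singularity category of $U_0$ to finite-dimensional $\ZZ/2$-graded vector spaces, with inverse $\cK$ \cite{Knorrer}.

\begin{defn}
A \emph{frame} of $E$ is an equivalence $\theta\colon V\to K(E)$ with $V$ finite.
\end{defn}

For example, the unit $V\to K(\cK(V))$ is a frame.
Frames are stable under base change.

\begin{prop}\label{prop:frames}
\leavevmode
\begin{enumerate}
\item Frames exist \'etale locally on $\Spec R$.
\item The map $\cK(V)\to E$ adjoint to a frame has perfect cone.
\item Locally, any two frames are restrictions of a third one to direct summands, whose complements are sums of trivial factorisations.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The Koszul complex of $x,y,z,w$ on $K(E)$ is a bounded complex of $R$-flat factorisations, and its cohomology is finitely generated over $R$.
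Factorisations are modules over an $R$-algebra which is free of rank four.
Resolving by projective modules over this algebra and truncating, we get a quasi-isomorphism to the Koszul complex from a bounded complex of finite factorisations.
Its totalisation $V'\to K'$ is an equivalence.

Differentiating the identity $d^2=xy-zw$ gives $\cO_U$-linear null-homotopies for the action of $x,y,z,w$ on $K(E)$.
Hence $K'$ is a direct sum of copies of $K(E)$ and of its shift.
By Lemma \ref{lem:equiv}, the projection onto one copy of $K(E)$ defines an idempotent in $H^0\Hom(V',V')$.
The endomorphisms of $V'$ form a finite $R$-algebra, so this idempotent lifts to an idempotent endomorphism over the henselisation of $R$ at any point.
The lift and the relevant homotopy are defined on an \'etale neighbourhood, and there the image of the lift is a frame.

(2) By Kn\"orrer's theorem the cone is perfect on every closed fibre.
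As both sheaves are $R$-flat, it is perfect.

(3) Given frames $\theta$ and $\theta'$, Lemma \ref{lem:equiv} yields a homotopy equivalence $g\colon V\to V'$ and a homotopy between $\theta'g$ and $\theta$.
The homotopy extends $\theta$ and $\theta'$ to the mapping cylinder of $g$.
The quotients of the cylinder by $V$ and by $V'$ are contractible, so they split off.
\end{proof}

We need three stacks.
\begin{itemize}
\item $\fZ_n=[\{AA'=A'A=\tau\}/\mathrm{GL}_n\times\mathrm{GL}_n]$ is the stack over $B$ of factorisations of rank $(n,n)$. Its fibre over $0$ is $\fZ_{n,0}$.
\item $\tZ_n$ parameterises $V\in\fZ_{n,0}$ together with a subbundle $W\subset V_1$ such that $dV_0\subset W\subset\ker d$.
\item $\fK$ parameterises complexes $P^1\to P^2\to P^3$ of vector bundles with $\rk P^2=\rk P^1+\rk P^3$.
\end{itemize}

\begin{lem}\label{lem:stacks}
\leavevmode
\begin{enumerate}
\item Adding a trivial factorisation is a smooth morphism $\fZ_n\to\fZ_{n+1}$. Adding a complex $\cO\xrightarrow{1}\cO$ is a smooth morphism $\fK\to\fK$.
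\item The contractible locus of $\fZ_n$ is smooth over $B$, and it is dense in $\fZ_{n,0}$.
\item The stack $\fK$ is a local complete intersection. The morphism $\tZ_n\to\fK$ given by $V_1/W\to V_0\to W$ is smooth.
\item The projective morphism $\tZ_n\to\fZ_{n,0}$ pushes the cycle $[\tZ_n]$ forward to $[\fZ_{n,0}]$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A trivial summand with a complement is specified by a generator and a linear functional.
Both lift along nilpotent thickenings.

(2) Smoothness follows from (1), starting with $n=0$.
A point over $0$ is a sum of trivial factorisations and of copies of the rank $(1,1)$ factorisation $(0,0)$.
The latter is the limit of the contractible ones $(\epsilon,0)$.

(3) Complexes of ranks $(a,a+c,c)$ are cut out by $ac$ equations in $(a+c)^2$ variables.
The locus where the second map has corank $j$ has dimension $(a+c)^2-ac-j^2$.
So this scheme is an irreducible complete intersection, in which the exact complexes are dense.
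A point of $\tZ_n$ is a point of $\fK$ together with an extension of $P^1$ by $P^3$, whence the smoothness.

(4) The morphism is an isomorphism over the contractible locus.
This locus is dense in the target by (2), and in the source by the proof of (3).
\end{proof}

\subsection{Perverse Coherent Sheaves}
Let $\cT\subset\Coh(Y)$ consist of the sheaves with $R^1f_*=0$.
Let $\cF$ be the extension closure of the sheaves $\cO_{C_p}(k)$ with $k\le-2$.
These form a torsion pair, and the tilt $\langle\cF[1],\cT\rangle$ is Bridgeland's category of perverse coherent sheaves of perversity zero \cite{BrFlops,VdB}.
On it $Rf_*$ is an exact functor to $\Coh(X)$.
The kernel of $Rf_*$ is the category $\cS$ of direct sums of the $S_p$.
We call a perverse sheaf $\tE$ \emph{$\cS$-free} if $\Hom(S_p,\tE)=0$ for all $p$.

After exchanging $z$ and $w$ if necessary, on $f^{-1}(U_0)$ the matrix $\varphi$ factors as $\cO^2\to\cO(1)\to\cO^2$, where $\cO(1)$ has degree one on $C_p$.
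By Van den Bergh's theorem \cite{VdB}, perverse sheaves on $f^{-1}(U_0)$ are modules over $\End(\cO\oplus\cO(-1))$, and likewise in flat families.
Explicitly, $\tE$ corresponds to the sheaves $E=Rf_*\tE$ and $E'=Rf_*\tE(1)$, with maps $a\colon E^2\to E'$ and $b\colon E'\to E^2$.
Their components satisfy $b_ia_j=\varphi_{ij}$ on $E$ and $a_jb_i=\varphi_{ij}$ on $E'$.
The resolution $\cO(-1)\to\cO^2\to\cO^2\to\cO(-1)$ of $S_p$ gives
\begin{equation}\label{eq:RHomS}
\RHom(S_p,\tE)=\big[E'\xrightarrow{b}E^2\xrightarrow{\psi}E^2\xrightarrow{a}E'\big]
\end{equation}
in degrees $0$ to $3$.

\begin{prop}\label{prop:lifts}
Assume $t=0$ in $R$, and let $\theta\colon V\to K(E)$ be a frame.
Flat families $\tE$ of $\cS$-free perverse sheaves with $Rf_*\tE=E$ correspond functorially to subbundles $W\subset V_1$ with $dV_0\subset W\subset\ker d$.
Moreover, $\theta$ induces a quasi-isomorphism from $[W\to V_1\to V_0\to W]$ to \eqref{eq:RHomS}.
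\end{prop}
\begin{proof}
By \eqref{eq:RHomS}, the family is $\cS$-free exactly when $b$ is injective on fibres.
If $b$ is injective, the first set of relations determines $a$, and the second becomes $\psi b=0$.
So lifts of $E$ are subsheaves $\varphi E^2\subset E'\subset\ker\psi$ with $E^2/E'$ flat over $R$.

The module $\ker\psi/\varphi E^2$ is killed by $x,y,z,w$, so its subsheaves are its $R$-submodules.
By Lemma \ref{lem:equiv}, $\theta$ identifies it with the odd cohomology of $V$.
Thus $E'=\varphi E^2+\theta(W)$ sets up a bijection with submodules $dV_0\subset W\subset\ker d$.

It remains to see that $E^2/E'$ is flat if and only if $V_1/W$ is.
Both quotients commute with base change, so by the local criterion we may assume $R$ to be Artinian.
Then $\theta$ is a homotopy equivalence between complexes of free modules.
It becomes an isomorphism after adding contractible summands, so the two quotients agree up to free summands.
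The final assertion follows by comparing the cohomology of the two complexes.
\end{proof}

In particular $\rk V_0-\rk V_1=\chi(S_p,\tE)=c_1(\tE)\cdot C_p$.

\subsection{Moduli}\label{sub:moduli}
Fix a Hilbert polynomial.
We consider two kinds of projective moduli scheme over $B$, each with a universal sheaf $E$ and a universal complex $I$.
\begin{enumerate}
\item[(a)] The space of Gieseker stable sheaves on the fibres of $\cX$, provided that it is fine and that no fibre has strictly semistable sheaves. We put $I=E$.
\item[(b)] The space of \emph{Joyce--Song pairs} $\cO(-kH)\to E$ \cite{LePotier,JS}. Here $E$ is Gieseker semistable, and the section does not factor through a proper subsheaf with the same reduced Hilbert polynomial. The integer $k$ is so large that $H^{>0}(E(kH))=0$ for all such $E$. We put $I=\cone(\cO(-kH)\to E)$.
\end{enumerate}
At each node, the number $\rk V_0-\rk V_1$ is independent of the frame, is locally constant, and vanishes where $t\ne0$.
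Let $M$ be the open and closed subscheme on which all these numbers vanish.
Its fibre $M_b$, for $b\ne0$, is the whole moduli space on $X_b$.

Let $\pi\colon M_Y\to M_0$ parameterise the $\cS$-free lifts $\tE$ of $E$.
They all have balanced class.
In case (b) the section lifts by adjunction, so in both cases we have a universal complex $\tI$ with $Rf_*\tI=I$.

Let $T\to M$ be an affine \'etale chart on which $E$ has a frame $V_p$ at each node.
We write $\fZ$ for the fibre product over $B$ of the corresponding stacks $\fZ_{n_p}$, $\fZ_0$ for its special fibre, and $\tZ$ for the product of the $\tZ_{n_p}$.
The frames define a morphism $T\to\fZ$, and Proposition \ref{prop:lifts} says that
\begin{equation}\label{eq:cartesian}
T\times_MM_Y=T\times_{\fZ}\tZ .
\end{equation}
Hence $\pi$ is proper.
If $L$ is ample on $Y$, then $\det R\Gamma(\tE\otimes L)$ restricts to $\bigotimes_p(\det W_p)^{L\cdot C_p}$ on the fibres of $\pi$, which is anti-ample.
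So $M_Y$ is a projective scheme.

\begin{lem}\label{lem:simple}
At a closed point $s\in M$ we have $\Ext^{<0}(I_s,I_s)=0$ and $\Hom(I_s,I_s)=\CC$.
The Atiyah class $\TT_{M/B}|_s\to\RHom(I_s,I_s)[1]$ is bijective on $H^0$ and injective on $H^1$.
The same holds for $M_Y$ and $\tI$.
\end{lem}
\begin{proof}
In case (a) this is the deformation theory of a simple sheaf \cite{Illusie}.
In case (b), deformations of the pair are governed by $\RHom(I[-1],E)$.
This maps to $\RHom(I,I)[1]$ with fibre $\RHom(I[-1],\cO(-kH))$.
By Serre duality and the choice of $k$, the only cohomology of this fibre in degrees $\le1$ is a copy of $\CC$ in degree zero, which is hit by $\mathrm{id}_I$.
Finally, $\Hom(I,E)$ consists of the endomorphisms of $E$ killing the section, so it vanishes by stability.

The same argument applies on $Y$.
Indeed, being $\cS$-free is an open condition, and an endomorphism of an $\cS$-free object is determined by its pushforward.
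\end{proof}

Consequently $M_Y$ and $M_b$, for $b\ne0$, carry the usual symmetric obstruction theories \cite{Thomas,HT}.
We write $[M_Y]^\vir$ and $[M_b]^\vir$ for the resulting zero-cycle classes.

\section{Virtual Classes}

This section uses the terminology of the appendix.

\subsection{A Relative Obstruction Theory}
On a singular fibre the complex $R\Gamma(I^\vee\otimes I)$ differs from $\RHom(I,I)$, and it is the former which is bounded above.
Let $\GG$ be the pushforward of $I^\vee\otimes I$ from $\cX\times_BM$ to $M$.
The fibres of $\cX$ are Gorenstein, so $\GG$ commutes with base change, and Serre duality gives
\[
H^i(\GG|_s)=\Ext^{3-i}(I_s,I_s)^* .
\]
By Lemma \ref{lem:simple}, $H^i(\GG)=0$ for $i>3$, and the trace is an isomorphism $H^3(\GG)\to\cO_M$.
We put $\Ob=H^2(\GG)$.

Take a chart $T$ with frames as above.
Set $G=I\otimes\tau_{\ge-1}\LL_{T/\fZ}$ and $\cK_p=\cK(V_p)$.
The maps $\cK_p\to E\to I$ give a commutative square
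\begin{equation}\label{eq:square}
\begin{tikzcd}
R\Gamma(I^\vee\otimes G)\ar[r]\ar[d]&\RHom(I,G)\ar[d]\\
\bigoplus_pR\Gamma(\cK_p^\vee\otimes G)\ar[r]&\bigoplus_p\RHom(\cK_p,G)
\end{tikzcd}
\end{equation}
whose top row is computed on $\cX_T$ and whose bottom row is computed on the neighbourhoods $U_T$ of the nodes.
This square is cartesian.
Indeed, $I$ is perfect away from the nodes, so the cone of $I^\vee\otimes G\to R\mathcal Hom(I,G)$ is supported at the nodes.
Its cohomology may therefore be computed on the $U_T$.
There it agrees with the corresponding cone for $\cK_p$, by Proposition \ref{prop:frames}(2).

The Atiyah class of $I$ relative to $\fZ$ is a cocycle of degree one in the upper right corner.
Since $\cK_p$ is pulled back from $\fZ$, its image in the lower right corner has a natural null-homotopy.\footnote{This is a version of the reduced Atiyah class \cite{Gillam}.}
Together with the zero element of the lower left corner, these data define a class in the upper left corner:
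\[
a_V\in H^1(\GG\otimes\tau_{\ge-1}\LL_{T/\fZ}).
\]

\begin{prop}\label{prop:weak}
The class $a_V$ is a weak obstruction theory for $T\to\fZ$.
\end{prop}
\begin{proof}
Fix a closed point $s$.
The cone of $\GG|_s\to\RHom(I_s,I_s)$ is $\bigoplus_p\Hom(V_{p,s},K(E_s))\simeq\bigoplus_p\End(V_{p,s})$.
By construction, $a_V$ is the first component of a morphism of triangles
\[
\begin{tikzcd}
\TT_{T/\fZ}|_s\ar[r]\ar[d]&\TT_{T/B}|_s\ar[r]\ar[d]&\TT_{\fZ/B}|_s\ar[d]\\
\GG|_s[1]\ar[r]&\RHom(I_s,I_s)[1]\ar[r]&\bigoplus_p\End(V_{p,s})[1].
\end{tikzcd}
\]
The other two components come from the Atiyah classes, relative to $B$, of $I$ and of the sheaves $\cK_p$.
The middle map is surjective on $H^0$ and injective on $H^1$, by Lemma \ref{lem:simple}.
On $H^{-1}$, the right map sends an infinitesimal automorphism of $V_{p,s}$ to its homotopy class, so it is surjective.
On $H^0$, it sends a first-order deformation of $V_{p,s}$ to its Kodaira--Spencer class in $\Ext^1(\cK_{p,s},\cK_{p,s})=H^1\End(V_{p,s})$, so it is bijective.
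By the four lemma, the left map is surjective on $H^0$ and injective on $H^1$.
\end{proof}

\subsection{The Smoothing}
Choose a vector bundle $\sF$ on $M$ with a surjection onto $\Ob$.
On each chart, $a_V$ defines a cone in $\sF|_T$.
Its base changes to $\fZ_0$ and to $\tZ$ define cones over $T\times_MM_0$ and, by \eqref{eq:cartesian}, over $T\times_MM_Y$.

\begin{lem}\label{lem:glue}
These cones do not depend on the frames.
They glue to cones $\sC\subset\sF$, $\sC_0\subset\sF|_{M_0}$ and $\widetilde\sC\subset\pi^*\sF$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:frames}(3), it suffices to compare a frame $V'$ with its restriction to a summand $V$ whose complement is a sum of trivial factorisations.
Then $T\to\fZ'$ factors through the smooth morphism $\fZ\to\fZ'$ of Lemma \ref{lem:stacks}(1), and $\tZ=\fZ\times_{\fZ'}\tZ'$.
The inclusion $\cK(V)\to\cK(V')$ is pulled back from $\fZ$, so it respects the null-homotopies.
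Hence $a_{V'}$ maps to $a_V$ under $\LL_{T/\fZ'}\to\LL_{T/\fZ}$, and Lemma \ref{lem:cones}(1) applies.
\end{proof}

\begin{defn}
The virtual class of $M_0$ is $[M_0]^\vir=0_{\sF}^![\sC_0]$.
\end{defn}

\begin{thm}\label{thm:smoothing}
The class $[M_0]^\vir$ is the specialisation of the relative virtual class of $M\setminus M_0$ over $B\setminus0$.
In particular, $\deg[M_0]^\vir=\deg[M_b]^\vir$ on each open and closed subscheme of $M$.
\end{thm}
\begin{proof}
Where $t\ne0$ we may use the frames $V_p=0$, for which $a_V$ is the ordinary Atiyah class.
So there $\sC$ is the cone which defines the relative virtual class.
By Lemma \ref{lem:stacks}(2), we may apply Lemma \ref{lem:cones}(3) on each chart.
It gives a rational equivalence between $[\sC_0]$ and the specialisation of $[\sC|_{t\ne0}]$.
By the comparison of frames in the proof of Lemma \ref{lem:glue}, these rational equivalences agree on overlaps.
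They are formal sums of rational functions on subvarieties, so they descend to $\sF|_{M_0}$.
Now apply $0_{\sF}^!$, which commutes with specialisation.
The last assertion follows from \cite[Proposition 7.2]{BF} and the properness of $M$ over $B$.
\end{proof}

\subsection{The Resolution}

\begin{thm}\label{thm:resolution}
We have $\pi_*[M_Y]^\vir=[M_0]^\vir$.
\end{thm}

Lemmas \ref{lem:stacks}(4) and \ref{lem:cones}(2) give an equality of cycles $\pi_*[\widetilde\sC]=[\sC_0]$.
So we have to show that $0^![\widetilde\sC]=[M_Y]^\vir$.
Frames exist only locally, and we first replace them by something global.

Let $T$ be an affine scheme, smooth over $M_Y$.
Choose complexes $P_p$ of vector bundles on $T$, in degrees $1,2,3$, with quasi-isomorphisms $P_p\to\RHom(S_p,\tI)=\RHom(S_p,\tE)$.
As $\tE$ is balanced, they define a morphism $T\to\fK^N$.
Let $J$ be the cone of the evaluation map $\bigoplus_pP_p\boxtimes S_p\to\tI$, and put $\GG'=\RHom(J,\tI)$.
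The source of the evaluation map is pulled back from $\fK^N$.
Naturality of Atiyah classes therefore gives a morphism of triangles
\begin{equation}\label{eq:triangles}
\begin{tikzcd}
\TT_{T/\fK^N}\ar[r]\ar[d,"a_P"]&\TT_T\ar[r]\ar[d]&\TT_{\fK^N}|_T\ar[d]\\
\GG'[1]\ar[r]&\RHom(\tI,\tI)[1]\ar[r]&\bigoplus_p\End(P_p)[1].
\end{tikzcd}
\end{equation}
Since $\fK$ is a complete intersection, $\TT_{\fK}[-1]$ is the subcomplex of $\End(P_p)$ formed by the terms of non-negative degree.
So the cone of the right map lies in degrees $\le-2$.

We have $f^!\cO_X=\cO_Y$.
Duality and the projection formula then give, for a perfect complex $Q$ on $Y\times T$ and any $G$ on $X\times T$,
\begin{equation}\label{eq:projection}
\RHom(Q,Lf^*G)=R\Gamma\big((Rf_*Q)^\vee\otimes G\big).
\end{equation}
As $Rf_*J=I$, we find $\GG|_T=\RHom(J,Lf^*I)$.
The counit $Lf^*I\to\tI$ thus induces a map $\GG|_T\to\GG'$.

\begin{lem}\label{lem:GG}
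The map $\GG|_T\to\GG'$ is an isomorphism on $H^i$ for $i\ge2$.
Hence $a_P$ is a weak obstruction theory with obstruction sheaf $\Ob|_T$.
\end{lem}
\begin{proof}
It suffices to show that the cone lies in degrees $\le0$ at each closed point.
This cone is $\RHom(J,Q)$, where $Q=\cone(Lf^*E\to\tE)$.
The complex $Q$ lies in degrees $\le0$ and has zero pushforward, so its cohomology sheaves belong to $\cS$.
The $S_p$ are spherical and mutually orthogonal, so $\RHom(S_p,J)=P_p[-2]$ lies in degrees $3$ to $5$.
By Serre duality $\RHom(J,S_p)$ lies in degrees $-2$ to $0$, which proves the first claim.
The second follows from \eqref{eq:triangles} and Lemma \ref{lem:simple}.
\end{proof}

\begin{lem}\label{lem:compare}
The cone in $\sF|_T$ defined by $a_P$ is the pullback of $\widetilde\sC$.
\end{lem}
\begin{proof}
The statement is \'etale local on $T$.
Near a point, any choice of $P_p$ is the sum of the minimal one and of complexes $\cO\xrightarrow{1}\cO$.
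By Lemmas \ref{lem:stacks}(1) and \ref{lem:cones}(1), the cone is independent of the choice.
So we may assume that frames exist and, by Proposition \ref{prop:lifts}, that $P_p=[V_1/W\to V_0\to W]$.
Then $T\to\fK^N$ factors through the smooth morphism $\tZ\to\fK^N$.
It is enough to prove that $a_V$ maps to $a_P$, when both are taken relative to $\tZ$.

Apply Proposition \ref{prop:lifts} to the sheaf $\cK_p$, its unit frame and the subbundle $W$.
This gives a family of perverse sheaves $\tK_p$ on $f^{-1}(U_0)$, and a factorisation of the evaluation map as
\[
P_p\boxtimes S_p\longrightarrow\tK_p\longrightarrow\tI .
\]
The first arrow is pulled back from $\tZ$, and the second pushes forward to $\cK_p\to I$.
Let $Q$ be the cone of the second arrow.
Then $\RHom(S_p,Q)=0$ by Proposition \ref{prop:lifts}, and $Rf_*Q$ is perfect by Proposition \ref{prop:frames}(2).
On each fibre, the cone of $Lf^*Rf_*Q\to Q$ is bounded, has cohomology in $\cS$, and is right orthogonal to $S_p$.
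So it vanishes, and $Q=Lf^*Rf_*Q$.

Set $\widetilde G=\tI\otimes\tau_{\ge-1}\LL_{T/\tZ}$ and $G=Rf_*\widetilde G$.
Omitting the sums over $p$, we have a diagram
\[
\begin{tikzcd}[row sep=small]
\RHom(\tI,Lf^*G)\ar[r]\ar[d]&\RHom(\tI,\widetilde G)\ar[r]\ar[d]&\RHom(\tI,f^!G)\ar[d]\\
\RHom(\tK_p,Lf^*G)\ar[r]\ar[d]&\RHom(\tK_p,\widetilde G)\ar[r]\ar[d]&\RHom(\tK_p,f^!G)\\
0\ar[r]&\RHom(P_p\boxtimes S_p,\widetilde G).
\end{tikzcd}
\]
The cones of $Lf^*G\to\widetilde G\to f^!G$ have zero pushforward, and $Q$ is a pullback.
Hence the two upper squares are cartesian.
By \eqref{eq:projection} and adjunction, their composite is the square \eqref{eq:square}.

Consider the Atiyah class of $\tI$ together with its null-homotopy on $\tK_p$.
It pushes forward to the corresponding datum for $I$ and $\cK_p$.
So the element it defines in the upper left corner is $a_V$.
Its restriction to $P_p\boxtimes S_p$ is the datum which defines $a_P$.
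This says that $\GG|_T\to\GG'$ sends $a_V$ to $a_P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resolution}]
As $M_Y$ is projective, Jouanolou's trick gives an affine scheme $T$ which is a torsor under a vector bundle on $M_Y$.
Pullback to $T$ is an isomorphism on Chow groups.
The middle map of \eqref{eq:triangles} defines the pullback of $[M_Y]^\vir$.
By Lemma \ref{lem:compare}, the left map defines the pullback of $0^![\widetilde\sC]$.
The map $H^3(\GG')\to\Ext^3(\tI,\tI)$ is a surjection of line bundles, hence an isomorphism.
So the two classes agree by Lemma \ref{lem:lci}.
\end{proof}

\begin{rmk}
Take $M=\cX$, the moduli space of points, with frame $(\varphi,\psi)$.
The subbundles $W$ of rank one give the flop of $Y$.
Those of ranks zero and two give $2N$ reduced points.
The two theorems then say that $-e(X_b)=-e(Y)+2N$, where $e$ is the topological Euler characteristic.
\end{rmk}

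\section{Identities}

We proceed in two steps.
Applying the previous section to pairs, we compare semistable sheaves on $X_b$ with perverse sheaves on $Y$.
We then trade perverse sheaves for ordinary ones, and this produces the MacMahon factor.

\subsection{Hall Algebras}
We work in the motivic Hall algebras of $\Coh(Y)$ and $\Coh(X_b)$ \cite{BrIntro}.
In a product, the left factor is the subobject.
Let $\sL$ be the class of the affine line.
An element is \emph{regular} if it is a combination of classes of schemes, where $\sL$ and the $[\mathbb P^n]$ are allowed in denominators.
Let $\QQ[\Gamma]$ have basis $\sx^\alpha$, with
\[
\sx^\alpha\sx^\beta=(-1)^{\chi(\alpha,\beta)}\sx^{\alpha+\beta},\qquad
\{\sx^\alpha,\sx^\beta\}=\chi(\alpha,\beta)\,\sx^\alpha\sx^\beta .
\]
We use three known facts.
\begin{enumerate}
\item[(H1)] The regular elements form a subalgebra which is commutative modulo $\sL-1$. The quotient is a Poisson algebra, with bracket the commutator divided by $\sL-1$. The Euler characteristic weighted by the Behrend function of the stack of sheaves is a Poisson homomorphism $\int$ from this quotient to $\QQ[\Gamma]$ \cite[Theorems 5.1, 5.2]{BrIntro}, \cite{JS}.
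\item[(H2)] Let $\cW$ be a subcategory closed under extensions and direct summands. Suppose that its objects form an open substack of finite type in each class, and that each class has finitely many decompositions into classes of non-zero objects. Then $(\sL-1)\log1_{\cW}$ is regular. This is Joyce's no-poles theorem \cite{Joyce}, in the form of \cite{BR,BCR}. We put $\eta(\cW)=\int(\sL-1)\log1_{\cW}$. Conjugation by $1_{\cW}$ preserves regular elements and induces $\exp\{\eta(\cW),-\}$.
\item[(H3)] If $\cW$ consists of the direct sums of a spherical sheaf of class $\gamma$, then $\eta(\cW)=-\sum_{k\ge1}\sx^{k\gamma}/k^2$ \cite[\S6.1]{JS}. So conjugation by $1_{\cW}$ induces $\sx^\alpha\mapsto(1-\sx^\gamma)^{\chi(\gamma,\alpha)}\sx^\alpha$.
\end{enumerate}

Hilbert polynomials on $Y$ are taken with respect to $f^*H$.
A sheaf of dimension $d\ge2$, on any of our threefolds, has Hilbert polynomial $a_dk^d+a_{d-1}k^{d-1}+\cdots$ with $a_d>0$.
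We call $a_d$ its \emph{multiplicity} and $a_{d-1}/a_d$ its \emph{slope}.
It is \emph{slope-semistable} if it is pure and has no subsheaf of larger slope.
Let $\mathrm{SS}_{d,\mu}$ be the category formed by these sheaves of slope $\mu$, together with zero.

\begin{defn}\label{def:DT}
On $X_b$ and on $Y$, the numbers $\DT(\alpha)$ are defined by $\eta(\mathrm{SS}_{d,\mu})=-\sum_\alpha\DT(\alpha)\sx^\alpha$.
\end{defn}

On $X_b$ these are the invariants of Joyce and Song.
The class $f^*H$ is not ample, and we shall check that the definition makes sense on $Y$ in the proof of Theorem \ref{thm:main}.
When there are no strictly semistable sheaves, $\DT(\alpha)$ is the weighted Euler characteristic of the moduli space.

To make sense of infinite sums, we fix $d$ and $\mu$ and discard the classes of multiplicity above an arbitrary bound.
We then allow series in which, for each $c$, only finitely many classes have Euler characteristic at least $c$.
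Slope-semistable sheaves on $X$ or $X_b$ which satisfy these bounds form a bounded family \cite[Theorem 4.4]{Langer}.

\subsection{A Poisson Subalgebra}
For $\alpha\in\Gamma_Y$ put
\[
e_p(\alpha)=\chi(\alpha,S_p)=-c_1(\alpha)\cdot C_p,\qquad u_p=\sx^{[S_p]},\qquad g_\alpha=\prod_p(1-u_p)^{e_p(\alpha)_+},
\]
where $e_+=\max(e,0)$.
Let $\mathcal R\subset\QQ[\Gamma_Y]$ be the span of the elements $g_\alpha\sx^\alpha$.
Define a linear map $\spe\colon\mathcal R\to\QQ[\Gamma_{X_b}]$ by discarding the unbalanced terms and sending $\sx^\alpha$ to $\sx^{f_*\alpha}$ for balanced $\alpha$.
Note that $\spe(u_p)=1$.

\begin{lem}\label{lem:poisson}
The subspace $\mathcal R$ is a Poisson subalgebra, and $\spe$ is a homomorphism of Poisson algebras.
\end{lem}
\begin{proof}
By the Leibniz rule,
\[
\{g_\alpha\sx^\alpha,g_\beta\sx^\beta\}=g_\alpha g_\beta\,\sx^\alpha\sx^\beta\Big(\chi(\alpha,\beta)-\sum_p\frac{c_pu_p}{1-u_p}\Big),\qquad
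c_p=e_p(\alpha)e_p(\beta)_+-e_p(\beta)e_p(\alpha)_+ .
\]
Clearly $g_{\alpha+\beta}$ divides $g_\alpha g_\beta$.
If $c_p\ne0$ then $e_p(\alpha)$ and $e_p(\beta)$ have opposite signs, so even $(1-u_p)g_{\alpha+\beta}$ divides $g_\alpha g_\beta$.
Thus $\mathcal R$ is closed under products and brackets.

Compatibility with $\spe$ is clear if $\alpha$ and $\beta$ are both balanced, or if $\alpha+\beta$ is not.
In the remaining case $e_p(\beta)=-e_p(\alpha)$ for all $p$, and these numbers are not all zero.
By Lemma \ref{lem:friedman}, $g_\alpha g_\beta$ is then a product of at least two factors $1-u_p$.
Every term of the product and of the bracket retains one of them, so it is killed by $\spe$.
\end{proof}

Let $h$ be a reduced Hilbert polynomial of positive degree.
Let $\mathcal A_h$ be the category of perverse sheaves whose pushforward is zero or Gieseker semistable with reduced Hilbert polynomial $h$.
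Its objects are sheaves, because a non-zero subobject in $\cF[1]$ would give a zero-dimensional subsheaf of the pushforward.
Let $\cW_h\subset\mathcal A_h$ consist of the $\cS$-free objects, balanced or not.
By Proposition \ref{prop:lifts}, those of bounded multiplicity form a bounded family, so (H2) applies.

\begin{lem}\label{lem:divisible}
The element $\eta(\cW_h)$ lies in $\mathcal R$.
\end{lem}
\begin{proof}
Let $\cW_h'\subset\mathcal A_h$ consist of the objects with no non-zero map to any $S_p$.
For these $E'$ is a quotient of $E^2/\psi E^2$ by a subspace of the finite-dimensional space $\ker\varphi/\psi E^2$.
So they too form a bounded family in each multiplicity.
There are no extensions among the $S_p$, so every object of $\mathcal A_h$ has a maximal subobject in $\cS$ and a maximal quotient in $\cS$.
This gives
\[
1_{\cS}*1_{\cW_h}=1_{\mathcal A_h}=1_{\cW_h'}*1_{\cS}.
\]
Here we also allow power series in the $u_p$, which makes sense because $Y$ is projective.
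Take logarithms and apply (H3).
For the terms with first Chern class $D$ we obtain
\[
\eta(\cW_h')_D=\eta(\cW_h)_D\cdot\prod_p(1-u_p)^{D\cdot C_p}.
\]
In each multiplicity both $\eta$'s are finite sums.
They therefore lie in a free module over the group ring of the lattice spanned by the $[S_p]$.
If $D\cdot C_p$ and $D\cdot C_{p'}$ have opposite signs, then $[C_p]$ and $[C_{p'}]$ are not proportional, so $1-u_p$ and $1-u_{p'}$ are coprime.
Hence $\eta(\cW_h)_D$ is divisible by $\prod_p(1-u_p)^{(-D\cdot C_p)_+}$.
\end{proof}

\subsection{A First Identity}
Let $\mathrm{SS}_h$ be the category of Gieseker semistable sheaves on $X_b$ with reduced Hilbert polynomial $h$.

\begin{thm}\label{thm:perverse}
We have $\spe\eta(\cW_h)=\eta(\mathrm{SS}_h)$.
\end{thm}
\begin{proof}
We first express the pair invariants in terms of $\eta$, as in \cite{JS}.
Let $\cW$ be either category, and choose $k\gg0$ in terms of the bound on multiplicities.
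Write $\chi_k(\alpha)=\chi(\alpha(kH))$.
Let $\sigma$ be the automorphism of the Hall algebra which multiplies the part of class $\alpha$ by $\sL^{\chi_k(\alpha)}$.
Let $\partial$ be the derivation $\sx^\alpha\mapsto\chi_k(\alpha)\sx^\alpha$.

The element $\sigma(1_{\cW})$ parameterises objects of $\cW$ together with a map from $\cO(-kH)$.
Let $\mathcal P$ parameterise Joyce--Song pairs, or on $Y$ their $\cS$-free lifts, including the zero pair.
A section of a semistable sheaf $E$ lies in a smallest subsheaf $E_1$ with the same reduced Hilbert polynomial.
On $Y$, an $\cS$-free lift of $E$ has a unique subobject which lifts $E_1$ and has $\cS$-free quotient.
Locally this subobject is given by $E'\cap E_1^2$.
Hence in both cases $\sigma(1_{\cW})=\mathcal P*1_{\cW}$.

Put $\epsilon=\log1_{\cW}$ and $\delta=\sigma(\epsilon)-\epsilon$.
Then $\delta$ is regular and $\int\delta=\partial\eta$, where $\eta=\eta(\cW)$.
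The element $g(s)=e^{s(\epsilon+\delta)}*e^{-s\epsilon}$ satisfies $g(1)=\mathcal P$ and $g'(s)=g(s)*e^{s\operatorname{ad}\epsilon}(\delta)$.
So it is regular, and solving the differential equation after integration gives
\begin{equation}\label{eq:pairs}
\int\mathcal P=\exp\Big(\sum_{j\ge0}\frac{\{\eta,-\}^j(\partial\eta)}{(j+1)!}\Big).
\end{equation}
Since $\chi_k(\alpha)>0$ for the classes involved, the right side determines $\eta$, by induction on the multiplicity.

The space of pairs of class $\alpha$ is smooth of relative dimension $\chi_k(\alpha)$ over the stack of sheaves.
By Behrend's theorem \cite{Behrend}, the coefficient of $\sx^\alpha$ in $\int\mathcal P$ is $(-1)^{\chi_k(\alpha)}$ times the degree of the corresponding part of $[M_b]^\vir$.
On $Y$ the same holds with $[M_Y]^\vir$, for balanced $\alpha$.
Decompose $M$ according to the locally constant function $L\mapsto\chi(E\otimes L)$.
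Then \eqref{eq:push} and Theorems \ref{thm:smoothing} and \ref{thm:resolution} show that $\spe\int\mathcal P_Y=\int\mathcal P_{X_b}$.
By Lemmas \ref{lem:poisson} and \ref{lem:divisible}, $\spe$ commutes with the right side of \eqref{eq:pairs}.
The theorem follows.
\end{proof}

\subsection{Main Identity}

\begin{thm}\label{thm:main}
In Situation \ref{situation}, let $r\ge0$ and let $D$ be a numerical divisor class on $X_b$, with $(r,D)\ne(0,0)$.
Each coefficient of $f_*\DT_{r,D}(Y)$ is a finite sum, and
\[
\DT_{r,D}(X_b)=\mathrm M\big((-1)^rq\big)^{-rN}\cdot f_*\DT_{r,D}(Y).
\]
\end{thm}
\begin{proof}
Fix $d\ge2$ and $\mu$.
Let $\cW$ be the category of $\cS$-free perverse sheaves whose pushforward lies in $\mathrm{SS}_{d,\mu}(X)$.
The Harder--Narasimhan filtration of the pushforward, for Gieseker stability, lifts uniquely to a filtration with $\cS$-free factors.
So $1_{\cW}$ is the ordered product of the $1_{\cW_h}$, over the polynomials $h$ of degree $d$ and slope $\mu$.
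On $X_b$, the element $1_{\mathrm{SS}_{d,\mu}}$ is the product of the $1_{\mathrm{SS}_h}$ in the same order.
By the Baker--Campbell--Hausdorff formula, $\eta(\cW)$ and $\eta(\mathrm{SS}_{d,\mu}(X_b))$ are the same Lie series in the $\eta(\cW_h)$ and in the $\eta(\mathrm{SS}_h)$ respectively.
Lemmas \ref{lem:poisson} and \ref{lem:divisible} and Theorem \ref{thm:perverse} now give
\begin{equation}\label{eq:slope}
\spe\eta(\cW)=\eta(\mathrm{SS}_{d,\mu}(X_b)).
\end{equation}

For a sheaf $G$ on $Y$, let $G_0$ be its maximal subsheaf of dimension less than $d$.
Let $\mathcal U$ consist of the sheaves with $G_0\in\cF$ and $G/G_0\in\mathrm{SS}_{d,\mu}(Y)$.
Modifications along the $C_p$ change only the constant term of a Hilbert polynomial, so they do not affect slopes.
Also, $\cF$ is closed under subsheaves and extensions.
Therefore, if $G'\subset G$ has quotient in $\cF$, then $G\in\mathcal U$ if and only if $G'\in\mathcal U$.

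We claim that $\mathcal U\cap\cT=\cW$.
For $G\in\cT$, the condition $G_0\in\cF$ says that $G$ has no non-zero subsheaf in $\cT$ of dimension less than $d$.
If $f_*G$ is pure of dimension $d$, such a subsheaf has zero pushforward and lies in $\cS$.
Conversely, the image of a non-zero map $S_p\to G$ is such a subsheaf.
So is the image of $f^*Q\to G$, for any non-zero $Q\subset f_*G$ of dimension less than $d$.
Thus $G_0\in\cF$ exactly when $G$ is $\cS$-free and $f_*G$ is pure, which proves the claim.

Using the torsion pair $(\cT,\cF)$, we obtain
\[
1_{\cF}*1_{\mathrm{SS}_{d,\mu}(Y)}=1_{\mathcal U}=1_{\cW}*1_{\cF}.
\]
Non-zero objects of $\cF$ have negative Euler characteristic, and there are finitely many with each value.
So $\mathrm{SS}_{d,\mu}(Y)$, which is the set of pure objects of dimension $d$ in $\mathcal U$, is constructible and defines a series of the kind we allow.
Its logarithm is conjugate to $\log1_{\cW}$ by $1_{\cF}$, so it becomes regular after multiplication by $\sL-1$.
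This justifies Definition \ref{def:DT} on $Y$ and proves the finiteness assertion.

By Harder--Narasimhan filtrations, $1_{\cF}$ is an ordered product of the elements in (H3) for the spherical sheaves $\cO_{C_p}(-m-1)$, with $m\ge1$.
Such a sheaf has class $\gamma_{p,m}=(0,0,C_p,-m)$, and $\chi(\gamma_{p,m},\alpha)=rm$ for balanced $\alpha$ of rank $r$.
For the terms of rank $r$ and first Chern class $D$ this gives
\[
\eta(\cW)_{r,D}=\eta(\mathrm{SS}_{d,\mu}(Y))_{r,D}\cdot\prod_p\prod_{m\ge1}(1-\sx^{\gamma_{p,m}})^{rm}.
\]
Apply $\spe$ and write $Q^\beta q^n$ for $\sx^{(r,D,-\beta,-n)}$.
Multiplication by $\sx^{\gamma_{p,m}}$ becomes multiplication by $(-1)^{rm}q^m$, so the product becomes $\mathrm M((-1)^rq)^{-rN}$.
Combining this with \eqref{eq:slope}, and summing over $\mu$ when $r=0$, gives the formula.
\end{proof}

\begin{rmk}
As an illustration, let $X$ be a general quintic containing a plane, so that $N=16$ and $e(Y)=-168$.
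On a smooth quintic, the ideal sheaves of a point in a hyperplane section form a $\mathbb P^3$-bundle over the quintic, with virtual count $-800$.
On $Y$ the same construction gives only $-672$.
But for each $p$ there is also a $\mathbb P^3$ of ideal sheaves of $C_p$ in a hyperplane section, and a $\mathbb P^3$ of their twisted duals.
These supply the missing $16\cdot2\cdot(-4)=-128$.
\end{rmk}

\appendix
\section{Cones}

Our complexes may have cohomology in negative degrees.
We check here that this is harmless.

Let $T\to\fZ$ be a morphism from an affine scheme to an Artin stack.
Represent $\LL_{T/\fZ}$, or its truncation $\tau_{\ge-1}\LL_{T/\fZ}$, by finite projective modules in degrees $\le0$.
Let $\TT$ be the termwise dual.
Let $\GG$ be a bounded above complex of finite projective modules, with $H^3(\GG)$ projective and $H^i(\GG)=0$ for $i>3$.
A class in $H^1(\GG\otimes\LL_{T/\fZ})$ is the same as a homotopy class of maps $a\colon\TT\to\GG[1]$.

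\begin{defn}
The map $a$ is a \emph{weak obstruction theory} if, at every closed point, it is surjective on $H^0$ and injective on $H^1$.
Its \emph{obstruction sheaf} is $\Ob=H^2(\GG)$.
\end{defn}

The summand $H^3(\GG)[-3]$ splits off, and we discard it.

\begin{lem}\label{lem:pot}
A weak obstruction theory factors as $\TT\to\EE\to\GG[1]$, where the first map is dual to a perfect obstruction theory and the cone of the second lies in degrees $\le-1$.
\end{lem}
\begin{proof}
The cone of $a$ is exact in degree zero on every closed fibre.
As $T$ is affine, it is homotopy equivalent to a sum $\mathsf D^{\le-1}\oplus\mathsf D^{\ge1}$ of complexes of projective modules in the indicated degrees.
Let $\EE$ be the cone of $\mathsf D^{\ge1}[-1]\to\TT$.
Its terms lie in degrees $\ge0$, and it fits in a triangle $\EE\to\GG[1]\to\mathsf D^{\le-1}$.
So $\EE$ is fibrewise exact in degrees $\ge2$, and is homotopy equivalent to a complex in degrees $0$ and $1$.
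The cone of $\TT\to\EE$ is $\mathsf D^{\ge1}$, which is the condition for an obstruction theory.
\end{proof}

By \cite{BF}, the intrinsic normal cone $\mathfrak c_{T/\fZ}$ is then a closed substack of $[\EE^1/\EE^0]$.
A surjection $\sF\to\Ob=H^1(\EE)$ from a vector bundle lifts to a smooth surjection $\sF\to[\EE^1/\EE^0]$.
We call the preimage $\sC(a)\subset\sF$ of $\mathfrak c_{T/\fZ}$ the \emph{cone defined by} $a$.
The class $0_{\sF}^![\sC(a)]$ is the virtual pullback of $[\fZ]$ \cite{Manolache}.

On points with values in an affine $T$-scheme, the map from $\mathfrak c_{T/\fZ}$ to $\Ob$ is injective on isomorphism classes.
It depends only on the natural transformation $H^1(\TT\otimes-)\to\Ob\otimes-$ induced by $a$.
This transformation therefore determines $\sC(a)$.
It also determines the smooth map $\sC(a)\to\mathfrak c_{T/\fZ}$ up to local isomorphism.
In particular, cycles and rational equivalences on $\mathfrak c_{T/\fZ}$ pull back to $\sC(a)$ unambiguously.
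By \cite[Proposition 7.1]{BF}, weak obstruction theories are stable under base change in $\fZ$.

\begin{lem}\label{lem:cones}
\leavevmode
\begin{enumerate}
\item The formation of $\sC(a)$ commutes with smooth pullback in $T$. If $\fZ\to\fZ'$ is smooth and $a$ is induced by a weak obstruction theory $a'$ for $T\to\fZ'$, then $\sC(a)=\sC(a')$.
\item Let $\pi\colon\tZ\to\fZ$ be projective with $\pi_*[\tZ]=[\fZ]$, and let $\tilde a$ be the base change of $a$. Then $\pi_*[\sC(\tilde a)]=[\sC(a)]$ as cycles.
\item Let $\fZ\to B$ be smooth at the generic points of $\fZ_0$, and let $a_0$ be the base change of $a$ to $\fZ_0$. There is a canonical rational equivalence between $[\sC(a_0)]$ and the specialisation of $[\sC(a)|_{t\ne0}]$. It is compatible with the operations in (1).
\end{enumerate}
\end{lem}
\begin{proof}
Locally, embed $T$ in a scheme $Z$ which is smooth over $\fZ$.
Then $\mathfrak c_{T/\fZ}$ is the quotient of the normal cone $C_{T/Z}$ by a vector bundle.
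Part (1) follows, since the same $Z$ serves for $\fZ'$.
Part (2) is the corresponding statement for normal cones, shown in the proof of \cite[Proposition 4.2]{Fulton}.

Part (3) is Vistoli's rational equivalence, whose canonicity is due to Kresch \cite{Kresch}.
We recall it in the form we need.
Let $\lambda$ be the parameter of the deformation of $Z$ to $C_{T/Z}$, and consider the symbol $\{t,\lambda\}$ on the total space.
The divisors of its tame symbols, along all prime divisors, sum to zero \cite{Rost}.
The prime divisors on which only $\lambda$ vanishes contribute the specialisation of $[C_{T/Z}|_{t\ne0}]$.
Those on which only $t$ vanishes contribute $-[C_{T_0/Z_0}]$.
Those on which both vanish are components of $C_{T/Z}$, and their tame symbols are the required rational equivalence.
This construction commutes with smooth pullback in $Z$.
Applying this to the two projections from $Z\times_{\fZ}Z$ shows that it descends to $\mathfrak c_{T/\fZ}$.
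\end{proof}

\begin{lem}\label{lem:lci}
Let $\fZ$ be the quotient of a local complete intersection by a product $G$ of general linear groups.
Let $(a_1,a_2,a_3)$ be a morphism from the triangle $\TT_{T/\fZ}\to\TT_T\to\TT_{\fZ}|_T$ to a triangle $\GG_1[1]\to\GG_2[1]\to\GG_3[1]$.
Assume that $a_1$ and $a_2$ are weak obstruction theories, that $H^3(\GG_1)\to H^3(\GG_2)$ is an isomorphism, and that the cone of $a_3$ lies in degrees $\le-2$.
Then $0^![\sC(a_1)]=0^![\sC(a_2)]$ in $A_*(T)$.
\end{lem}
\begin{proof}
Discard the common summand in degree three.
Let $\EE_1$ be given by Lemma \ref{lem:pot} for $a_1$.
Let $\EE_2$ be the pushout of $\EE_1\leftarrow\TT_{T/\fZ}\to\TT_T$.
The map $\TT_T\to\EE_2$ has the same cone as $\TT_{T/\fZ}\to\EE_1$.
Moreover, $\EE_2$ is an extension of $\TT_{\fZ}|_T$ by $\EE_1$, so it is perfect and lies in degrees $\le1$.
Hence $\EE_2$ is dual to a perfect obstruction theory on $T$.
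The cone of $\EE_2\to\GG_2[1]$ lies in degrees $\le-1$, so this theory defines the cone $\sC(a_2)$.
By construction $\EE_1$, $\EE_2$ and $\TT_{\fZ}$ form a compatible triple.
The claim is now the functoriality of virtual pullbacks \cite[Theorem 4.8]{Manolache}, applied to $T\to\fZ\to BG$.
\end{proof}

\end{document}
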